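\documentclass[leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\RR{\mathbb R}
\newcommand\fM{\mathfrak M}
\newcommand\fm{\mathfrak m}
\newcommand\fp{\mathfrak p}
\newcommand\eoe{\hfill$\diamond$}
\DeclareMathOperator\trdeg{trdeg}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{comment}[theorem]{Comment}
\newtheorem{example}[theorem]{Example}

\title{Linearly ordered commutative rings\\
and the word problem for $f$-rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

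\begin{document}
\maketitle

\begin{abstract}
An $f$-ring is a subdirect product of linearly ordered rings.
\citet{BP} asked for a solution of the word problem for free
$f$-rings. We solve it in the commutative case, with or without
identity, by proving that the universal theory of linearly ordered
commutative rings is decidable. For integral domains this is due to
Tarski, but nilpotent elements satisfy systems of inequalities that
have no solution in an ordered field. We adapt Lorenzen's
\emph{regularisation}, in the form given to it by \citet{CLN}: finite
case distinctions on signs enumerate the unsolvable systems. We show
that the solvable systems can be enumerated too. An order on a
finitely generated algebra is described by finitely many linear forms
whose signs agree over given subfields, and the existence of such
forms has a finite certificate, obtained by passing repeatedly to
residue fields.
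\end{abstract}

\section*{Introduction}

Rings are commutative throughout. An \emph{ordered ring} is a ring
with a translation-invariant linear order in which products of
nonnegative elements are nonnegative. It may have nilpotent elements,
and it may be zero. ``Positive'' means strictly positive. Rings have
an identity unless the contrary is allowed explicitly.

\citet{Lor50,Lor53} replaced the linear orders of a group by finite
case distinctions: an inequality is accepted if it follows from every
way of giving signs to some finite list of elements. \citet{CLN} call
this \emph{regularisation} and show that it generates a
lattice-ordered group. In two instances they also eliminate the case
distinctions. For the finest system of ideals, what remains is a
linear inequality (their Proposition~4.11). For Dedekind ideals, it is
an equation of integral dependence (their Theorem~4.20).

The construction makes sense for a ring, where a chosen sign
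propagates to sums and to products. Our main result,
Theorem~\ref{main}, is that the relation so obtained is decidable.
Regularisation itself is one half of the algorithm. The other half
uses ordered vector spaces and value groups,
together with tools from the theory of valued fields.

\subsection*{The word problem for $f$-rings}

The word problem for free $f$-rings is among the problems that close
the article of \citet{BP}; see \citet{Mad} for the history of the
subject. The identities of ordered fields are decided by the method of
\citet{Tar}. However, \citet{HI} found that some of them fail in
commutative ordered rings, and \citet{Isb} proved that they have no
finite basis. Tarski's theorem therefore says nothing about the
identities of all commutative $f$-rings, and to our knowledge their
decidability has remained open.

The closest recent result is due to \citet[Theorem~D]{DMS}, who prove
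that the universal theory of linearly ordered commutative
\emph{monoids} is decidable. We answer the same question for rings, by
an argument that does not use their theorem (see
Corollary~\ref{final}).

\begin{theorem*}
The universal theory of ordered commutative rings is decidable. The
word problem for finitely presented commutative $f$-rings, and in
particular for free ones, is uniformly solvable. Both statements hold
with or without identity.
\end{theorem*}

\subsection*{Outline of the article}

Section~\ref{s1} defines the regularisation of a ring.
Section~\ref{s2} decomposes nonnegative bilinear forms and introduces
compatibility problems, which concern orders on fields.
Section~\ref{s3} translates orders on an algebra into solutions of
such problems. Section~\ref{s4} shows that the solvable compatibility
problems can be enumerated. Section~\ref{s5} assembles the decision
procedure.

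The proof that the procedure terminates belongs to classical
mathematics and gives no bound on its running time. Finitely generated
$\QQ$-algebras and fields are given by finite presentations. We use
freely that one can compute equality, linear and algebraic dependence
over a finitely generated subfield, minimal polynomials, kernels of
module maps, and preimages of ideals \citep[see][]{Sei,MRR}.

\section{The regularisation of a ring}\label{s1}

\subsection{Definition}

In this subsection, the ring $A$ need not have an identity. Write
$\langle y_1,\dots,y_m\rangle$ for the least subset of $A$ that
contains $0,y_1,\dots,y_m$ and is closed under sums and products. It
consists of the elements that become nonnegative when the $y_i$ are
forced to be so.

\begin{definition}[compare {\citealp[Definition~4.1]{CLN}}]
For nonempty finite subsets $X,Y$ of $A$, write $X\vdash Y$ if there
are $x_1,\dots,x_m\in A$ such that each of the $2^m$ sets
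$\langle\pm x_1,\dots,\pm x_m\rangle$ meets $Y-X$. The relation
$\vdash$ is the \emph{regularisation} of $A$.
\end{definition}

Since $X\vdash Y$ means $X-Y\vdash0$, it suffices to study the
conclusion $0$.

\begin{proposition}\label{reg}
Let $A$ be countable. Then $X\vdash0$ holds if and only if no
homomorphism from $A$ to an ordered ring makes all elements of $X$
positive.
\end{proposition}

\begin{proof}
Let $h$ be such a homomorphism. Given $x_1,\dots,x_m$, choose the
signs so that $h(\pm x_i)\ge0$. Then
$\langle\pm x_1,\dots,\pm x_m\rangle$ misses $-X$.

Conversely, suppose that $X\vdash0$ fails, and list $A$ as
$x_1,x_2,\dots$. K\"onig's lemma gives a sequence of signs such that
all the sets $\langle\pm x_1,\dots,\pm x_m\rangle$ miss $-X$. Their
union $C$ is closed under sums and products, and $C\cup-C=A$. Hence
$C\cap-C$ is an ideal, $C$ orders the quotient, and the elements of
$X$ are positive there.
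\end{proof}

Thus $X\vdash Y$ says that $\min h(X)\le\max h(Y)$ for every
homomorphism $h$ to an ordered ring. In particular, $\vdash$ is a
regular entailment relation on the additive group of $A$, in the sense
of \citet[Definition~2.3]{CLN}.

\subsection{Ordered fields do not suffice}

\begin{example}
This example is of the kind found by \citet{HI}. In an ordered field,
positive elements cannot satisfy
\[
x_1y_2>x_2y_1,\qquad y_1z_2>y_2z_1,\qquad z_1x_2>z_2x_1,
\]
as one sees by multiplying the inequalities. Now take the polynomial
ring over $\QQ$ in $x_1,x_2,y_1,y_2,z_1,z_2$ modulo the monomials of
degree $3$, and give the variables the weights $0,1,3,4,9,10$. List
the monomials by degree, then by weight. The only ties are the three
pairs displayed, and we put the left-hand sides first. Give each
nonzero element the sign of its first coefficient. A nonzero product
has the product of the first terms as its first term. So this ring is
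ordered, and it solves the system.\eoe
\end{example}

\section{Ordered vector spaces and compatibility problems}\label{s2}

\subsection{Case distinctions produce simplicial cones}

\begin{lemma}\label{simplex}
Let $M$ be a finite-dimensional linearly ordered vector space over an
ordered field. For every finite set of nonnegative vectors, there is a
basis of positive vectors in which they all have nonnegative
coordinates.
\end{lemma}

\begin{proof}
Start with any positive basis $(b_i)$ and treat the vectors one at a
time. Suppose that $x=\sum x_ib_i\ge0$ has a coordinate $x_i<0$. Then
it has a coordinate $x_j>0$. Put $y=x_ib_i+x_jb_j$. If $y>0$, replace
$b_j$ by $y$; if $y<0$, replace $b_i$ by $-y$. In both cases the cone
generated by the basis grows, and $x$ has one nonzero coordinate
fewer. Repeat until no coordinate of $x$ is negative.
\end{proof}

\subsection{Nonnegative linear and bilinear forms}

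A \emph{half-space} of a vector space $M$ over an ordered field is a
subset $C$, closed under sums and under multiplication by nonnegative
scalars, such that $C\cup-C=M$.

\begin{lemma}\label{forms}
Let $K$ be an $\aleph_1$-saturated ordered field and $F$ a countable
subfield. Let $C$ and $C'$ be half-spaces of finite-dimensional
$F$-vector spaces $M$ and $M'$.
\begin{enumerate}
\item There is an $F$-linear map $\lambda\colon M\to K$ with
$C=\{x\mid\lambda(x)\ge0\}$.
\item Every $F$-bilinear map $\beta\colon M\times M'\to K$ that is
nonnegative on $C\times C'$ is a finite sum
$\beta(x,y)=\sum_i\varphi_i(x)\psi_i(y)$, where the maps
$\varphi_i\colon M\to K$ and $\psi_i\colon M'\to K$ are $F$-linear and
nonnegative on $C$ and on $C'$ respectively.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\beta$ vanishes on $(C\cap-C)\times M'$. So in both items we
may divide by $C\cap-C$ and suppose that $C$ orders $M$ linearly. In
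(2) we look for a sum of $\dim M$ terms. The unknown maps are then
given by finitely many elements of $K$, subject to countably many
polynomial equations and inequalities. By saturation, it suffices to
meet the requirements with $C$ replaced by a finite subset. Take a
basis $(b_i)$ for this subset from Lemma~\ref{simplex}, and let
$(\varphi_i)$ be the dual basis. Then $\lambda=\sum\varphi_i$ is
positive on the nonzero vectors of the subset, and
$\psi_i=\beta(b_i,\cdot)$ is nonnegative on $C'$.
\end{proof}

\begin{comment}
The change of basis in Lemma~\ref{simplex} is a version over a field
of the classical Perron transformation. The fact used in (2), that
tensoring with a simplicial cone leaves only one notion of positivity,
is familiar in convexity \citep[see][]{NP}.\eoe
\end{comment}

\subsection{Compatibility problems}

Let $F$ be a subfield of an ordered field $K$. Two vectors
$\lambda,\mu\in K^r$ are \emph{compatible over $F$} if
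\[
(a\cdot\lambda)(a\cdot\mu)\ge0\quad\text{for all }a\in F^r.
\]

\begin{definition}
A \emph{compatibility problem}, or \emph{problem} for short, consists
of a tower $L_0\subseteq\dots\subseteq L_n$ of finitely generated
fields of characteristic $0$ and of finitely many \emph{constraints}
$(e,\lambda,\mu)$. Here $0\le e\le n$ is the \emph{level} of the
constraint, and $\lambda,\mu$ are vectors over $L_n$ of the same
length. A \emph{solution} is an order on the field $L_n$ such that,
for each constraint, $\lambda$ and $\mu$ are compatible over $L_e$.
\end{definition}

An inequality $x\ge0$ is the constraint $(0,(1),(x))$.

\begin{example}
The vectors $(1,\sqrt t)$ and $(1,2\sqrt t)$ are compatible over
$\QQ(t)$ exactly when no element of $\QQ(t)$ lies between $\sqrt t$
and $2\sqrt t$. This holds if $t$ is infinitesimal. It fails for every
archimedean order, and it fails if $\QQ(t)$ is replaced by its real
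closure.\eoe
\end{example}

Call a problem \emph{elementary} if the two vectors of each constraint
are linearly dependent over $L_n$.

\begin{lemma}\label{elementary}
A problem with an archimedean solution is elementary. One can decide
whether an elementary problem has a solution.
\end{lemma}

\begin{proof}
Two independent real linear forms take opposite signs on a nonempty
open set, hence at a rational point. This proves the first assertion.

An elementary problem asks that finitely many nonzero elements of
$L_n$ be positive. Write $L_n=\QQ(y)(\theta)$, with $y$ a
transcendence basis and $f(y,\theta)=0$ for an irreducible polynomial
$f(y,Y)$. After multiplication by squares, the elements are
polynomials $g_i(y,\theta)$. If there is a solution, then the system
$f=0$, $\partial f/\partial Y\ne0$, $g_i>0$ is solvable in a real
closed field, hence in $\RR$. Conversely, the implicit function
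theorem moves a real solution to one at which $y$ is algebraically
independent, and this embeds $L_n$ into $\RR$. So Tarski's algorithm
decides the question.
\end{proof}

\section{From ordered algebras to compatibility problems}\label{s3}

In this section, $A$ is a nonzero finitely generated $\QQ$-algebra and
$X$ is a finite subset of $A\setminus\{0\}$.

\subsection{Forms on a module}

Let $P=\QQ[t_1,\dots,t_d]$ be a polynomial ring. For $0\le e\le d$,
put $P_e=\QQ[t_1,\dots,t_e]$ and $F_e=\QQ(t_1,\dots,t_e)$. Let
$\pi_e\colon P\to P_e$ be the substitution of $0$ for
$t_{e+1},\dots,t_d$, and let $L$ be a field containing $F_d$. A
\emph{form of level $e$} on a $P$-module $N$ is an additive map
$\varphi\colon N\to L$ with $\varphi(px)=\pi_e(p)\varphi(x)$ for
$p\in P$.

\begin{lemma}\label{test}
Let $\varphi,\psi$ be forms of levels $e\le e'$ on a $P$-module $N$
generated by $g_1,\dots,g_r$. Let $G$ be the list of the $g_i$ and of
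the $t_hg_i$ with $h>e$. Suppose that $L$ is ordered, with
$|t_h|\le1$ for $h>e$. Then $\varphi(x)\psi(x)\ge0$ holds for all
$x\in N$ if and only if the vectors $\varphi(G)$ and $\psi(G)$ are
compatible over $F_e$.
\end{lemma}

\begin{proof}
Both forms are $P_e$-linear, so necessity follows by clearing
denominators. For sufficiency, write
$x=\sum c_ig_i+\sum p_{hi}t_hg_i$ with $c_i\in P_e$ and $p_{hi}\in P$.
Then $\varphi(x)=\sum c_i\varphi(g_i)$. By the hypothesis on the
$t_h$, some $c\in F_e$ bounds all the $|\pi_{e'}(p_{hi})|$. The affine
function
\[
(z_{hi})\longmapsto\varphi(x)
\Bigl(\sum c_i\psi(g_i)+\sum z_{hi}\psi(t_hg_i)\Bigr)
\]
is nonnegative at the points with all $z_{hi}=\pm c$, by
compatibility. It is therefore nonnegative on the cube that they span,
and its value at $z_{hi}=\pi_{e'}(p_{hi})$ is $\varphi(x)\psi(x)$.
\end{proof}

\subsection{Frames}

The following definition collects the algebraic data that underlie an
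order. No order occurs in it.

\begin{definition}\label{frame}
A \emph{frame} for $A$ consists of
\begin{itemize}
\item a polynomial subring $P=\QQ[t_1,\dots,t_d]$ over which $A$ is
finite, and a finitely generated field $L\supseteq F_d$;
\item a chain of ideals $0=N_0\subsetneq\dots\subsetneq N_q=A$ with a
subchain $0=I_0\subsetneq\dots\subsetneq I_m=A$;
\item a finite set $\Phi$ of forms with values in $L$, each defined on
some $N_k$.
\end{itemize}
They are subject to two conditions.
\begin{enumerate}
\item[(F1)] For each $j\ge1$, a form $\lambda_j\in\Phi$ is given with
domain $I_j$ and kernel $I_{j-1}$.
\item[(F2)] Suppose that $N_kN_l\ne0$, and let $j$ be least with
$N_kN_l\subseteq I_j$. Then there are $\varphi_i,\psi_i\in\Phi$, of
the same level as $\lambda_j$ and with domains $N_k$ and $N_l$
respectively, such that
\[
\lambda_j(xy)=\sum\nolimits_i\varphi_i(x)\psi_i(y)
\qquad(x\in N_k,\ y\in N_l),
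\]
and such that $\ker\varphi_1\subseteq N_{k-1}$ and
$\ker\psi_1\subseteq N_{l-1}$.
\end{enumerate}
The problem \emph{associated} with the frame and with $X$ has the
tower $F_0\subseteq\dots\subseteq F_d\subseteq L$ and the following
constraints:
\begin{itemize}
\item $1-t_h^2\ge0$, for $h$ greater than the least level of a form in
$\Phi$;
\item for any two forms in $\Phi$, restricted to the smaller of their
domains, the constraint of Lemma~\ref{test};
\item $\lambda_j(x)\ge0$, for $x\in X\cap(I_j\setminus I_{j-1})$.
\end{itemize}
\end{definition}

One can decide whether given data form a frame. Indeed, the $N_k$ are
finitely presented $P$-modules, and a form is given by its values on
generators. A form of level $e$ takes its values in a
finite-dimensional $F_e$-space, so its kernel is that of a computable
$P$-linear map to a power of $P_e$. The identity in (F2) need only be
checked on pairs of generators.

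\subsection{Every order comes from a frame}

\begin{proposition}\label{framed}
The algebra $A$ has an order that makes $X$ positive if and only if it
has a frame whose associated problem is solvable.
\end{proposition}

\begin{proof}
\emph{Suppose that a frame and a solution are given.} Declare
$x\in I_j\setminus I_{j-1}$ positive if $\lambda_j(x)>0$. By (F1),
this is a linear order on the additive group, and it makes $X$
positive. By Lemma~\ref{test}, applied to $\varphi$ and $\lambda_j$,
each $\varphi\in\Phi$ is nonnegative on the positive elements of its
domain.

Let $x\in N_k\setminus N_{k-1}$ and $y\in N_l\setminus N_{l-1}$ be
positive. If $N_kN_l\ne0$, then (F2) gives
$\lambda_j(xy)\ge\varphi_1(x)\psi_1(y)>0$. Thus
\begin{equation}\label{alt}
N_kN_l=0\quad\text{or}\quad xy>0,
\end{equation}
and $A$ is an ordered ring.

\emph{Suppose that $A$ is ordered and that $X$ is positive.} The
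convex subgroups of $A$ form a chain. If $I$ is a convex ideal, then
so is $(I:S)=\{a\mid aS\subseteq I\}$, for every subset $S$. We build
a frame in four steps.

\emph{1. The ideals $I_j$.} Given a convex ideal $I_{j-1}\ne A$, the
ideals $(I_{j-1}:x)$ with $x\notin I_{j-1}$ form a chain. As $A$ is
noetherian, this chain has a greatest element $\fp_j$, which is prime.
Put $I_j=(I_{j-1}:\fp_j)$. Then $I_j$ is convex, and $I_j/I_{j-1}$ is
a nonzero torsion-free $A/\fp_j$-module. Starting from $I_0=0$, we
reach $A$ after finitely many steps.

\emph{2. The ideals $N_k$.} For fixed $j$, the ideals $(I_j:S)$ form a
chain on which $J\mapsto(I_j:J)$ is an order-reversing involution.
This chain satisfies both chain conditions, so it is finite. Let
$(N_k)$ list all these ideals, for all $j$; they include
$I_j=(I_j:1)$. For $x\in N_k\setminus N_{k-1}$ and
$y\in N_l\setminus N_{l-1}$, we have
\begin{equation}\label{rect}
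xy\in I_j\quad\Longrightarrow\quad N_kN_l\subseteq I_j.
\end{equation}
Indeed, $J=(I_j:y)$ and $J'=(I_j:J)$ belong to the chain and contain
$x$ and $y$ respectively. Hence they contain $N_k$ and $N_l$.

\emph{3. The forms $\lambda_j$.} The primes $\fp_j$ are convex, so
they form a chain. Noether normalisation for a chain of ideals
\citep[V, \S3, no.~1]{Bou} gives $P=\QQ[t_1,\dots,t_d]$, with $A$
finite over $P$, such that $\fp_j\cap P=\ker\pi_{e_j}$ for some $e_j$.
For $h>e_j$ we have $|t_h|<1$, because $\fp_j$ is proper and convex.
The order that $A$ induces on $P$ extends to $F_d$. Let $K$ be an
$\aleph_1$-saturated ordered field extending $F_d$.

Put $e=e_j$, and regard $F_e$ as a $P$-algebra through $\pi_e$. The
module $I_j/I_{j-1}$ is linearly ordered, and it is finite and
torsion-free over $P_e$. So it embeds into the linearly ordered
$F_e$-space $(I_j/I_{j-1})\otimes_PF_e$. Lemma~\ref{forms}(1) gives a
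form $\lambda_j\colon I_j\to K$ of level $e$, with kernel $I_{j-1}$,
that is nonnegative on nonnegative elements.

\emph{4. The products.} Let $k,l,j$ be as in (F2), and put $e=e_j$.
The elements $x\otimes p^{-1}$ with $0\le x\in N_k$ and $0<p\in P_e$
form a half-space of $N_k\otimes_PF_e$, and likewise for $N_l$. The
map $(x,y)\mapsto\lambda_j(xy)$ induces a bilinear map on these spaces
that is nonnegative on the half-spaces. Lemma~\ref{forms}(2) gives the
identity in (F2), with forms $\varphi_i,\psi_i$ that are nonnegative
on nonnegative elements.

The kernels of these forms are convex subgroups. Since convex
subgroups form a chain, some $x\in N_k\setminus N_{k-1}$ lies in every
$\ker\varphi_i$ that is not contained in $N_{k-1}$. Choose
$y\in N_l\setminus N_{l-1}$ in the same way for the $\psi_i$. By
\eqref{rect} and the minimality of $j$, we have $\lambda_j(xy)\ne0$.
So $\varphi_i(x)\psi_i(y)\ne0$ for some $i$, and we may suppose that
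$i=1$. This gives the two inclusions in (F2).

Let $\Phi$ consist of all the forms constructed, and let
$L\subseteq K$ be generated over $F_d$ by their values on generators.
Any two of these forms have a nonnegative product on their common
domain. By Lemma~\ref{test}, the order of $L$ solves the associated
problem.
\end{proof}

\begin{comment}
Step~2 derives a finite set of residuals from a chain condition. The
same idea underlies the finite embeddability theorems of
\citet{BvA}.\eoe
\end{comment}

\section{The reduction of a compatibility problem along a
valuation}\label{s4}

\subsection{Reminders on valued fields}

Valuations are written additively, with $v0=\infty$, and all residue
fields have characteristic $0$. An extension is \emph{immediate} if it
enlarges neither the value group nor the residue field. We use three
known facts. For the first two, see \citet{Kap} and \citet{vdD}. For
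the third, see \citet[\S1]{BE}.
\begin{enumerate}
\item[(V1)] The henselisation is immediate. Every valued field has a
spherically complete immediate extension, and spherically complete
fields are henselian. If $F'/F$ is immediate, then $F'$ embeds over
$F$, as a valued field, into every henselian extension of $F$ that is
spherically complete or $|F'|^+$-saturated.
\item[(V2)] In a henselian field, every subfield of the valuation ring
is contained in one that maps onto the residue field. If $\fm$ is the
maximal ideal, then the group $1+\fm$ is divisible.
\item[(V3)] Over a spherically complete field with a real valuation,
any two ultrametric norms on a finite-dimensional space have a common
orthogonal basis.
\end{enumerate}

Let $B_0\subseteq\dots\subseteq B_n$ be subrings of a valued field. A
\emph{henselian tower over $(B_e)$} is a valued field
$H_n\supseteq B_n$, in which the values of elements of $B_n$ compare
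as before, together with henselian subfields
$H_0\subseteq\dots\subseteq H_n$ such that $B_e\subseteq H_e$. These
towers are the models of a first-order theory that has a constant for
each element of $B_n$.

\subsection{Definition of a reduction}

\begin{definition}
A \emph{monomial tower} consists of
\begin{itemize}
\item finitely generated fields $k_0\subseteq\dots\subseteq k_n$ of
characteristic $0$;
\item groups $\Gamma_0\subseteq\dots\subseteq\Gamma_n=\Gamma$, with
$\Gamma$ free abelian of finite rank, and a linear order $\prec$ on
$\Gamma$ given lexicographically by finitely many integral linear
forms;
\item homomorphisms $c_e\colon\Gamma_e\to k_n^\times$ such that the
subrings
\[
B_e=\bigoplus\nolimits_{g\in\Gamma_e}k_e\,c_e(g)T^g
\]
of the group algebra $k_n[\Gamma]$ increase with $e$.
\end{itemize}
The ring $B_n=k_n[\Gamma]$ is valued by the $\prec$-least exponent.
\end{definition}

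The theory of henselian towers over a monomial tower has a computable
set of axioms.

A reduction prescribes a leading monomial for each coordinate of each
constraint, after a change of basis that prevents leading terms from
cancelling. We use the convention that a field with index $-1$ is
$\QQ$.

\begin{definition}\label{reduction}
Let $S$ be a problem with tower $(L_e)$. Discard the constraints in
which one of the vectors is zero, as they are void. A \emph{reduction}
of $S$ consists of the data (R1)--(R3), subject to (R4).
\begin{enumerate}
\item[(R1)] A problem $S^+$ and an index $0\le s\le n$. The tower of
$S^+$ satisfies $L'_e\supseteq L_e$. Its constraints are obtained by
replacing each $(e,\lambda,\mu)$ by $(e,Q\lambda,Q\mu)$, for some
invertible matrix $Q$ over $L'_e$. In each constraint of $S^+$ of
level at least $s$, the two vectors have their zero coordinates in the
same places.
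\item[(R2)] Rings $C_{s-1}=L'_{s-1}$ and
$C_e=C_{e-1}[y_e,\theta_e,1/h_e]$ for $e\ge s$, such that $C_e$ has
field of fractions $L'_e$ and $C_n$ contains the coordinates of the
constraints of $S^+$. Here $y_e$ is a finite family, algebraically
independent over $L'_{e-1}$. The element $\theta_e$ is a root of some
$f_e\in C_{e-1}[y_e][Y]$ that is irreducible over $L'_{e-1}(y_e)$. The
element $h_e\in C_{e-1}[y_e,\theta_e]$ is a nonzero multiple of
$f_e'(\theta_e)$ and of the leading coefficient of $f_e$. Thus $f_e$
is the only relation needed to present $C_e$ over $C_{e-1}$, once
$h_e$ is inverted.
\item[(R3)] A monomial tower with $k_e=L'_e$ for $e<s$; a nonzero
monomial $[x]\in B_n$ for each nonzero coordinate $x$ of a constraint
of $S^+$; and a formal proof, in the theory of henselian towers over
$(B_e)$, of the following existential sentence.
\begin{quote}
$(\sigma)$ There is a homomorphism of $L'_{s-1}$-algebras
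$\rho\colon C_n\to H_n$ such that $\rho(C_e)\subseteq H_e$ for
$e\ge s$, and $v(\rho x-[x])>v[x]$ for each such $x$.
\end{quote}
\end{enumerate}
Consider a constraint $(e,\lambda,\mu)$ of $S^+$ of length $r$. Write
$[\lambda_i]=\bar\lambda_iT^{\alpha_i}$ and
$[\mu_i]=\bar\mu_iT^{\beta_i}$, with exponent $\infty$ for a zero
coordinate. For $g\in(\Gamma_e\cup\{\infty\})^r$, let $J$ be the set
of indices at which $g_i+\alpha_i$ is finite and least. Define
$\lambda^g\in k_n^r$ by
\[
\lambda^g_i=c_e(g_i)\bar\lambda_i\quad(i\in J),\qquad
\lambda^g_i=0\quad(i\notin J).
\]
Define $J'$ and $\mu^g$ in the same way from the $\beta_i$ and the
$\bar\mu_i$. The pair $(J,J')$ is the \emph{type} of $g$.
\begin{enumerate}
\item[(R4)] For each constraint and each $g$, the nonzero coordinates
of $\lambda^g$ are linearly independent over $k_e$, and so are those
of $\mu^g$.
\end{enumerate}
The \emph{reduced problem} has the tower $(k_e)$. Its constraints are
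the inequalities $c_e(\gamma)\ge0$, for $\gamma$ in a basis of each
$\Gamma_e$, and the triples $(e,\lambda^g,\mu^g)$, for each constraint
of $S^+$ and one $g$ of each type that occurs.
\end{definition}

\begin{remark}\label{types}
If $g$ and $g'$ have the same type, then $g'_i-g_i$ is constant on $J$
and constant on $J'$. So $\lambda^{g'}$ and $\mu^{g'}$ are obtained by
multiplying $\lambda^g$ and $\mu^g$ by values of $c_e$. Hence (R4)
need only be checked once for each type. Moreover, a solution of the
reduced problem makes $\lambda^g$ and $\mu^g$ compatible over $k_e$
for \emph{every} $g$.

That $g$ has a given type is a condition in Presburger arithmetic, so
one can list the types that occur, with a representative of each. It
follows that the reductions of $S$ and their reduced problems can be
enumerated, uniformly in $S$.\eoe
\end{remark}

\subsection{Lifting a solution}

\begin{proposition}\label{lift}
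If the reduced problem of some reduction of $S$ is solvable, then so
is $S$.
\end{proposition}

\begin{proof}
It suffices to solve $S^+$. Order $k_n$ by a solution of the reduced
problem. Let $H_n$ be the henselisation of the field of fractions of
$B_n$, and let $H_e\subseteq H_n$ be that of $B_e$. These extensions
are immediate, so each nonzero element of $H_e$ has a leading
monomial, which lies in $B_e$. Order $H_n$ by the sign of the
coefficient of the leading monomial. Let $\rho$ be given by
$(\sigma)$.

Consider a constraint $(e,\lambda,\mu)$ of $S^+$, and let
$a\in H_e^r$. Write the leading monomial of $a_i$ as
$u_ic_e(g_i)T^{g_i}$ with $u_i\in k_e^\times$. If $a_i=0$, put $u_i=0$
and $g_i=\infty$. If $\lambda^g=0$, then every product
$a_i\,\rho\lambda_i$ is zero. Otherwise $u\cdot\lambda^g\ne0$ by (R4),
so that $u\cdot\lambda^g$ is the leading coefficient of
$a\cdot\rho\lambda$. The same holds for $\mu$. With
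Remark~\ref{types}, we obtain:
\begin{quote}
$(*)$ The vectors $\rho\lambda$ and $\rho\mu$ are compatible over
$H_e$, and the nonzero coordinates of each are linearly independent
over $H_e$.
\end{quote}

The map $\rho$ need not be injective, so we deform it. Take a variable
$z_y$ for each member $y$ of the families $y_s,\dots,y_n$. Define a
homomorphism of $L'_{s-1}$-algebras $\rho^+\colon C_n\to H_n[[z]]$,
with constant term $\rho$, one level after the other. Send $y$ to
$\rho y+z_y$, and lift the simple root $\rho\theta_e$ by Hensel's
lemma in $H_e[[z]]$. The image of $h_e$ is then a unit, and
$\rho^+(C_e)\subseteq H_e[[z]]$.

The map $\rho^+$ is injective on $L'_{s-1}[y_s,\dots,y_n]$. It is
therefore injective on the domain $C_n$, which is algebraic over that
ring. Order $H_n[[z]]$ by the sign of the coefficient of the least
monomial in $z$, for the degree-lexicographic order. This orders
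$C_n$, and hence $L'_n$.

Let us check a constraint of level $e\ge s$. We may suppose that
$a\in C_e^r$, and by (R1) that $\lambda$ and $\mu$ have no zero
coordinate. Suppose that $a\ne0$. Let $z^\nu$ be the least monomial
that occurs in $\rho^+a$, and let $a'\in H_e^r$ be its vector of
coefficients. By $(*)$, the elements $a'\cdot\rho\lambda$ and
$a'\cdot\rho\mu$ are nonzero and have the same sign. They are the
first coefficients of $\rho^+(a\cdot\lambda)$ and
$\rho^+(a\cdot\mu)$, as required.

For a constraint of level $e<s$, the map $\rho^+$ fixes
$a\in(L'_e)^r\subseteq H_e^r$. If $a\cdot\lambda$ and $a\cdot\mu$ are
nonzero, then the constant terms $a\cdot\rho\lambda$ and
$a\cdot\rho\mu$ of their images are nonzero and have the same sign,
again by $(*)$.
\end{proof}

\subsection{Existence of a reduction}

\begin{proposition}\label{exist}
Let $S$ be a problem with a nonarchimedean solution. Then $S$ has a
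reduction whose reduced problem is solvable and satisfies
\[
(\trdeg k_0,\dots,\trdeg k_n)<(\trdeg L_0,\dots,\trdeg L_n)
\]
in the lexicographic order.
\end{proposition}

\begin{proof}
Fix the solution. The convex hull of $\ZZ$ is a proper valuation ring
of $L_n$, of finite rank. Its greatest proper overring gives a
nontrivial valuation $w\colon L_n\to\RR\cup\{\infty\}$. This valuation
is \emph{convex}: $0\le x\le y$ implies $wx\ge wy$. Let $s$ be the
least index such that $w$ is nontrivial on $L_s$.

\emph{1. Completing the tower.} Take the ultrapower of the tower by a
nonprincipal ultrafilter on $\mathbb N$. Let $O$ be the convex hull of
$L_n$ in its ultrapower, and let $\tilde L_n$ be the residue field of
$O$. Let $\tilde L_e\subseteq\tilde L_n$ consist of the residues of
the elements of $O$ that lie in the ultrapower of $L_e$. Then
$\tilde L_n$ is an ordered extension of $L_n$, and taking standard
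parts extends $w$ to a convex real valuation on it.

Each constraint of level $e$ holds over $\tilde L_e$, because it holds
in the ultrapower and the residue map preserves $\ge$. Each
$\tilde L_e$ is spherically complete. Indeed, membership in a
decreasing sequence of closed balls is expressed in the ultrapower by
countably many conditions of the form $w(x-b_i)\ge\gamma_i-1/j$, and
these are finitely satisfiable.

Put $E_e=L_e$ for $e<s$ and $E_e=\tilde L_e$ for $e>s$. By (V1), there
is a spherically complete \emph{immediate} extension $E_s$ of $L_s$
inside $\tilde L_s$. The $E_e$ form a tower of henselian fields, and
each constraint of level $e$ holds over $E_e$. For $e\ge s$, the field
$E_e$ is cofinal in $E_n$.

\emph{2. Changing bases.} We claim that each constraint
$(e,\lambda,\mu)$ can be transformed by an invertible matrix over
$E_e$ so that
\begin{equation}\label{orth}
w(a\cdot\lambda)=\min_iw(a_i\lambda_i),\quad
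w(a\cdot\mu)=\min_iw(a_i\mu_i)\qquad(a\in E_e^r).
\end{equation}
If $e<s$, then $w$ is trivial on $E_e$. The sets
$\{a\mid w(a\cdot\lambda)\ge\gamma\}$, for $\gamma\le\infty$, then
form a flag of subspaces. So do those for $\mu$, and two flags have a
common adapted basis.

If $e\ge s$, then the maps $a\mapsto a\cdot\lambda$ and
$a\mapsto a\cdot\mu$ have the same kernel. Otherwise we would have,
say, $a\cdot\lambda=0\ne a\cdot\mu$ and $b\cdot\lambda\ne0$. As $E_e$
is cofinal, $b+ca$ would violate compatibility for some $c\in E_e$.
Now apply (V3) modulo the common kernel, and complete with a basis of
the kernel. This proves the claim, and the zero coordinates of the two
vectors are in the same places.

Let $L'_e\subseteq E_e$ be generated over $L_e$ by the entries of the
matrices used at levels at most $e$. This gives (R1), with $L'_e=L_e$
for $e<s$. Rings as in (R2) exist by the primitive element theorem.

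\emph{3. Choosing monomials.} Let $\fm_e$ be the maximal ideal of the
valuation ring of $E_e$. By (V2), there are increasing subfields
$\kappa_e\subseteq E_e$ that map isomorphically onto the residue
fields. There are also increasing groups $\fM_e$ such that
\[
\kappa_e^\times\subseteq\fM_e,\qquad
E_e^\times=\fM_e\times(1+\fm_e).
\]
Indeed, start with $\fM_{-1}=\QQ^\times$. The elements of $\fM_{e-1}$
of value $0$ lie in $\kappa_{e-1}$, so the group
$\fM_{e-1}\kappa_e^\times$ meets $1+\fm_e$ trivially. Since $1+\fm_e$
is divisible, it has a complement $\fM_e$ containing this group.

For $x\in E_n^\times$, let $[x]$ be its component in $\fM_n$. Let
$R_e$ be the ring of finite sums of elements of $\fM_e$, and let $M_e$
be its field of fractions. The ring $R_e$ is graded by $wE_e^\times$,
its nonzero homogeneous elements are those of $\fM_e$, and $E_e/M_e$
is immediate.

\emph{4. The sentence $(\sigma)$ holds in every henselian tower
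$(H_e)$ over $(R_e)$.} We may suppose that the tower is
$|E_n|^+$-saturated. It suffices to construct embeddings of valued
fields $\iota_e\colon E_e\to H_e$ over $M_e$, each extending the
previous one. Then the restriction of $\iota_n$ to $C_n$ witnesses
$(\sigma)$.

Suppose that $\iota_{e-1}$ is given, starting with the identity of
$\QQ$. The nonzero homogeneous elements of $R_{e-1}$ are invertible,
so $R_e$ has a basis $(b_i)$ over $R_{e-1}$ with $b_i\in\fM_e$. Let
$F$ be an immediate extension of $M_{e-1}$, inside $E_e$ or inside
$H_e$. For $a_i\in F$, the value of $\sum a_ib_i$ is the least value
of its terms. To see this, replace each $a_i$ by its leading monomial
in $\fM_{e-1}$: the terms of least value then add up to a nonzero
homogeneous element of $R_e$.

Apply this to $F=E_{e-1}$ and to $F=\iota_{e-1}(E_{e-1})$. We find
that $E_{e-1}\otimes_{R_{e-1}}R_e$ embeds into both $E_e$ and $H_e$,
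and receives the same valuation from each. So $\iota_{e-1}$ extends,
over $M_e$, to the compositum $E_{e-1}M_e$. The field $E_e$ is
immediate over this compositum, and (V1) gives $\iota_e$.

\emph{5. Keeping finitely many comparisons.} By the completeness
theorem, $(\sigma)$ has a proof from finitely many axioms of the
theory of henselian towers over $(R_e)$. These axioms and $(\sigma)$
mention finitely many elements of the $R_e$, hence finitely many
monomials in each $\fM_e$.

Choose increasing graded subrings $B_e\subseteq R_e$ that contain
these monomials, with $B_e=L_e$ for $e<s$. We want $B_e$ to be a
Laurent polynomial ring over a finitely generated field
$k_e\subseteq\kappa_e$, graded by a finitely generated group
$\Gamma_e\subseteq wE_e^\times$. To obtain it, take the group
generated by the monomials of $B_{e-1}$ and the finitely many new
ones, and let $k_e$ be generated by its elements of value $0$. By
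adding one monomial, we arrange that $\Gamma_e=wE_e^\times$ whenever
the latter group is cyclic.

Lift a basis of $\Gamma=\Gamma_n$ to positive monomials of $B_n$; this
defines the $T^\gamma$. Lift a basis of $\Gamma_e$ to positive
monomials of $B_e$; this defines the $c_e(g)T^g$, with $c_e(g)>0$.

There is a finite set $\Pi$ of positive elements of
$\Gamma\subseteq\RR$ such that the axioms used in the proof remain
true for every order on $\Gamma$ that makes $\Pi$ positive. We enlarge
$\Pi$ as follows. Consider a constraint whose level $e$ has a cyclic
value group, possibly $0$. Each finite difference
$\alpha_i-\alpha_j$ or $\beta_i-\beta_j$ has a position relative to
the elements of $\Gamma_e$, and this position is fixed by finitely
many comparisons. We add these comparisons to $\Pi$.

Now approximate the inclusion $\Gamma\to\RR$ by a rational linear form
that is positive on $\Pi$, and break its ties lexicographically. This
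defines $\prec$, and (R3) holds.

\emph{6. No new type appears.} Fix a constraint $(e,\lambda,\mu)$ of
$S^+$. Let $g\in(\Gamma_e\cup\{\infty\})^r$ have type $(J,J')$ for
$\prec$. We claim that some $g'\in(wE_e^\times\cup\{\infty\})^r$ has
the same type for the order of $\RR$. If $wE_e^\times$ is cyclic, then
$g'=g$ will do, by the choice of $\Pi$.

Otherwise $wE_e^\times$ is dense in $\RR$, and $e\ge s$. We show that
$\alpha_i-\beta_i$ is then the same for all nonzero coordinates. If
not, there are $i,j$ and $c\in E_e$ with
\[
\alpha_i-\alpha_j<wc<\beta_i-\beta_j.
\]
Then $\lambda_i\pm c\lambda_j$ has the sign of $\lambda_i$, whereas
$\mu_i\pm c\mu_j$ has the sign of $\pm c\mu_j$. One of the two choices
violates compatibility. It follows that $J=J'$, and we take
$g'_i=g_i$ on $J$ and $g'_i=\infty$ elsewhere.

\emph{7. The order induced on $k_n$ solves the reduced problem.} Keep
the notation of Step~6, and let $u\in k_e^r$. Apply \eqref{orth} to
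the vector with coordinates $u_ic_e(g_i)T^{g_i}$ on $J$ and $0$
elsewhere. It shows that $u\cdot\lambda^g\ne0$ unless $u$ vanishes on
$J$. The same argument applies to $\mu$, so (R4) holds.

Suppose now that $u\cdot\lambda^g$ and $u\cdot\mu^g$ are both nonzero.
The difference $g'_i-g_i$ is a constant $\delta$ on $J$ and a constant
$\delta'$ on $J'$. Choose positive $p,p'\in E_e$ of values
$\delta,\delta'$, with $p=p'$ if $J$ meets $J'$. Define $a\in E_e^r$
by
\[
a_i=p\,u_ic_e(g_i)T^{g_i}\ \ (i\in J),\qquad
a_i=p'u_ic_e(g_i)T^{g_i}\ \ (i\in J'),
\]
and $a_i=0$ elsewhere. Since $g'$ has type $(J,J')$, there are
$\gamma,\gamma'\in\Gamma$ such that
\[
a\cdot\lambda=p\,T^\gamma(u\cdot\lambda^g+\varepsilon),\qquad
a\cdot\mu=p'T^{\gamma'}(u\cdot\mu^g+\varepsilon'),
\]
with $w\varepsilon>0$ and $w\varepsilon'>0$. As $w$ is convex and
trivial on $k_n$, the compatibility of $\lambda$ and $\mu$ over $E_e$
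gives $(u\cdot\lambda^g)(u\cdot\mu^g)>0$.

Finally, $k_e=L_e$ for $e<s$. The field $k_s$ embeds into the residue
field of $E_s$, which is that of $L_s$. Since $w$ is nontrivial on
$L_s$ and trivial on $\QQ$, we have $\trdeg k_s<\trdeg L_s$.
\end{proof}

\begin{comment}
Step~4 is the embedding argument of Ax, Kochen and Ershov
\citep[see][]{vdD}, carried out along a tower. The use of their theory
to replace a place of a function field by a better one goes back to
\citet{KP}. Here the replacement must also preserve conditions that
quantify over subfields. Steps~1 and~2 make this possible by turning
them into conditions on finitely many leading monomials.\eoe
\end{comment}

\subsection{Enumerating the solvable problems}

\begin{theorem}\label{enum}
The solvable compatibility problems form a recursively enumerable set.
\end{theorem}

\begin{proof}
We claim that a problem is solvable if and only if a finite sequence
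of reductions leads from it to a solvable elementary problem. The
condition is sufficient by Proposition~\ref{lift}. It is necessary by
Lemma~\ref{elementary} and Proposition~\ref{exist}, because
$\mathbb N^{n+1}$ is well-ordered lexicographically. Such sequences
can be enumerated, by Remark~\ref{types} and Lemma~\ref{elementary}.
\end{proof}

\section{The decision procedure}\label{s5}

\subsection{Rings with identity}

\begin{theorem}\label{main}
There is an algorithm that, given a finitely presented ring $A$ and
nonempty finite subsets $X,Y$ of $A$, decides whether $X\vdash Y$.
\end{theorem}

\begin{proof}
We may suppose that $Y=\{0\}$. Run two enumerations in parallel. The
first looks for elements $x_1,\dots,x_m$ and for equalities in $A$
that witness $X\vdash0$. The second looks for a quotient of
$A\otimes\QQ$ in which no element of $X$ vanishes, together with a
frame whose associated problem is solvable. This is possible by
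Theorem~\ref{enum}.

If the second enumeration succeeds, then $X\vdash0$ fails, by
Propositions~\ref{framed} and~\ref{reg}. Conversely, suppose that
$X\vdash0$ fails. Then some homomorphism $h$ to an ordered ring makes
$X$ positive. Ordered rings are torsion-free, so $h(A)\otimes\QQ$ is
an ordered quotient of $A\otimes\QQ$ in which $X$ is positive. It is
finitely presented by Hilbert's basis theorem, and
Proposition~\ref{framed} provides the frame. So exactly one of the two
enumerations succeeds.
\end{proof}

\subsection{Rings without identity}

An ordered ring without identity need not embed into one with
identity. The next lemma describes what can go wrong.

\begin{lemma}\label{unit}
Let $D$ be an ordered $\QQ$-algebra, possibly without identity. Either
$D$ embeds into an ordered ring with identity, or there is $x\in D$
with the following properties. The ring $D[1/x]$ is nonzero and has an
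order for which $D\to D[1/x]$ is monotone; and if $Z$ is the kernel of
this map, then $ab\in Z$ implies $ab=0$.
\end{lemma}

\begin{proof}
If $xy\le y$ for all $x,y\ge0$, then $\QQ\oplus D$ is an ordered ring
for the lexicographic order. Otherwise take $x,y>0$ with $xy>y$. Then
$x$ is not nilpotent. The ideal $Z$ of elements killed by a power of
$x$ is convex, so the order passes to $D/Z$ and to $D[1/x]$.

For $a\ge x$ we have $(2xa-a)y\ge ay>0$, whence $a<2xa$. Let
$0\le b\in Z$. Iterating gives $0\le ab\le(2x)^kab=0$ for large $k$.
Since every element is bounded by some $a\ge x$, we get $DZ=0$.

Now let $a,b\ge0$ with $ab\in Z$. We have
$x(2xa-a)=(2x^2-x)a\ge0$, so $2xa-a$ is nonnegative or lies in $Z$. In
both cases $0\le ab\le2xab=0$.
\end{proof}

\begin{theorem}\label{main2}
Theorem~\ref{main} also holds for rings that are not required to have
an identity.
\end{theorem}

\begin{proof}
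We must again enumerate the cases in which $X\vdash0$ fails. First,
Theorem~\ref{main}, applied to $\ZZ\oplus A$, decides whether $X$ can
be made positive in an ordered ring with identity. If it cannot, we
look for a quotient $D$ of $A\otimes\QQ$, an element $x\in D$, and a
frame for $D[1/x]$ with the following properties. Here $Z$ is the
kernel of $D\to D[1/x]$, and we write $X$ for its image in $D$.
\begin{enumerate}
\item We have $DZ=0$. Whenever $N_kN_l=0$, the preimages of $N_k$ and
$N_l$ in $D$ have product $0$.
\item The problem associated with the frame and with the image of
$X\setminus Z$ is solvable.
\item No nonempty sum of elements of $X\cap Z$, with repetitions
allowed, is zero.
\end{enumerate}
Conditions (1) and (3) are decidable, and (2) is enumerable. If
$X\vdash0$ fails, such data exist by Lemma~\ref{unit} and
Proposition~\ref{framed}.

Conversely, suppose that they are given. By (3) and linear programming
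duality, the space $Z$ has a linear order that makes $X\cap Z$
positive \citep[compare][Proposition~4.11]{CLN}. Order $D[1/x]$ by
means of (2), and order $D$ lexicographically, with $Z$ convex. By (1)
and \eqref{alt}, a product of positive elements of $D$ is zero or
positive. So $D$ is an ordered ring in which $X$ is positive.
\end{proof}

\subsection{Universal sentences and the word problem}

\begin{corollary}\label{final}
The following hold with or without identity.
\begin{enumerate}
\item The universal theory of ordered commutative rings is decidable.
\item One can decide whether an equation follows from finitely many
given equations in all commutative $f$-rings.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) By trichotomy, the negation of a universal sentence asserts that
one of finitely many systems
\[
f_1=\dots=f_p=0,\qquad g_1>0,\ \dots,\ g_q>0
\]
has a solution. If $q=0$, the zero ring solves the system. Otherwise,
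let $A$ be the ring presented by the $f_i$. By Proposition~\ref{reg},
the system is unsolvable exactly when $g_1,\dots,g_q\vdash0$ holds in
$A$. Apply Theorem~\ref{main} or Theorem~\ref{main2}.

(2) An implication between equations is preserved by subdirect
products. So it holds in all commutative $f$-rings if and only if it
holds in all ordered commutative rings. In these, the lattice
operations are $\min$ and $\max$, and a case distinction removes them.
What remains is a universal sentence.
\end{proof}

\begin{remark}
One can also decide whether a finitely presented $\QQ$-algebra has an
order of its own that makes given elements positive. The positive
instances are enumerated by Proposition~\ref{framed} and
Theorem~\ref{enum}. The negative ones are enumerated by applying the
completeness theorem to the diagram of the algebra. By choosing signs
one element after the other, we see that such an order, if it exists,
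can be taken to be computable.\eoe
\end{remark}

\end{document}
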